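\documentclass[a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ginf}{\mathcal{G}^\infty}
\newcommand{\Cc}{\mathcal{C}^\infty_{\mathrm c}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lara}[1]{\langle #1\rangle}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Ad}{Ad}
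\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{{\bf Microlocal analysis on amenable Lie groups: wave front sets of representations and orbital supports}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the wave front set of every unitary representation of a connected amenable Lie group is the asymptotic cone of its orbital support. This includes all connected solvable groups, whether of type I or not. The formula was known for compact groups, for nilpotent groups and for tempered representations of reductive groups. We obtain it from two estimates, uniform over the unitary dual, which locate the approximate eigenvalues of the Lie algebra near the coadjoint orbits.
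\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Howe \cite{Howe} attached to a unitary representation $\pi$ of a Lie group $G$ a closed invariant cone $\WF(\pi)\subseteq\g^*$, which records the singular directions of the matrix coefficients. The orbit method attaches to $\pi$ another subset of $\g^*$, the orbital support $\Or(\pi)$. This is the union of the coadjoint orbits of the irreducible representations weakly contained in $\pi$. A basic problem is to find the groups for which the first set is the asymptotic cone of the second:
\begin{equation}\label{formula}
\WF(\pi)=\AC(\Or(\pi)).
\end{equation}
The formula makes it possible to read off the asymptotics of a Plancherel or branching problem without solving it. For compact connected groups it is due to Howe \cite{Howe}, and in the analytic category to Kashiwara and Vergne \cite{KV}. Harris, He and \'Olafsson \cite{HHO} proved it for tempered representations of real reductive algebraic groups, the irreducible case going back to Rossmann \cite{Ros}. Applications to homogeneous spaces are given in \cite{HW}. Budde and Weich \cite{BW} proved it for simply connected nilpotent groups. To our knowledge it was open for solvable groups, even for the class of exponential ones.

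Outside the known cases the character formula is no longer a sufficient tool. Already for the $ax+b$ group there are orbits which are not closed and whose Liouville measure is infinite on bounded sets. A general solvable group need not be of type I, and its representations may require complex polarizations. Moreover, $\pi$ may contain infinitely many irreducible representations, so all estimates must be uniform over the dual.

In this paper we prove \eqref{formula} for all unitary representations of all connected amenable Lie groups, that is, of all connected Lie groups whose Levi factor is compact (Theorem \ref{thm_main}). The class contains the compact, nilpotent and solvable connected groups and is closed under extensions.

We also express the result in terms of Garetto's microlocal analysis in the dual of a Colombeau algebra \cite{Gar}. There a net of distributions obeying one estimate uniform in $\eps$ is treated as a single object, a \emph{basic functional}. Its wave front sets are defined by ellipticity and then identified by means of the Fourier transform. We apply this to nets of matrix coefficients, in which the vectors, and with them the irreducible constituent and the frequency, move with $\eps$. Ellipticity at $\xi\in\g^*$ is measured by the number $d_\pi(\xi)$, the least error with which a unit vector can solve the system $d\pi(X)v=i\xi(X)v$, $X\in\g$. The heart of the paper is the pair of estimates
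\[
\dist(\xi,\Or(\pi))\le d_\pi(\xi)+C\quad(\xi\in\g^*),\qquad\qquad d_\pi(\ell)\le C\lara{\ell}^{1/2}\quad(\ell\in\Or(\pi)),
\]
where $C$ does not depend on $\pi$ (Theorem \ref{thm_estimates}). The main difficulty comes from induction. A representation induced from $E$ involves all the conjugates of $E$, and these distort the norm of the Lie algebra without bound. We therefore prove estimates for $E$ which hold, with one constant, for every norm dominating the spectral radius of the adjoint action.

Several ingredients come from earlier work. Microlocal calculi and localized vectors for representations were developed by Manchon \cite{Man} and by Nelson and Venkatesh \cite{NV}. For tuples of matrices the function $d_\pi$ appears in \cite{CLV}, and approximate spectra for compact groups are studied in \cite{LWWX}. Differentiating at each point of $G/E$ along the stabilizer of that point is an idea of Harris and Weich \cite{HW}. We also use coherent states \cite{Per} and wave packets \cite{CF}.

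The paper is arranged as follows. Section \ref{sec_wf} contains auxiliary material which turns bounds for $d_\pi$ into information on wave front sets. Section \ref{sec_orbits} recalls the orbit correspondence for amenable groups and presents the representations in a form suited to estimates. The uniform estimates are proved in Section \ref{sec_est}. Section \ref{sec_main} deduces \eqref{formula} and the asymptotics of the spectrum of $L^2(G/H)$ for every closed subgroup $H$. We first fix the notation and state the results which we quote.

\subsection{Notions of representation theory and of microlocal analysis}

Lie groups are second countable. Representations are unitary, strongly continuous and nonzero, and inner products are linear in the first variable. The Lie algebra $\g$ of $G$ has dimension $n$. It carries a Euclidean norm with $|[X,Y]|\le|X||Y|$ and an orthonormal basis $X_1,\dots,X_n$. We give $\g^*$ the dual norm, set $\lara{\xi}=(1+|\xi|^2)^{1/2}$, and write $x\xi$ for the coadjoint action. If $\spr(X)$ denotes the spectral radius of $\ad X$ on $\g_\C$, then
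\begin{equation}\label{sp}
\spr(X)=\spr(\Ad(x)X)\le|\Ad(x)X|,\qquad x\in G.
\end{equation}
The asymptotic cone $\AC(S)$ of $S\subseteq\g^*$ consists of $0$ and of all $\xi\ne0$ such that $\ell_k/|\ell_k|\to\xi/|\xi|$ for some $\ell_k\in S$ with $|\ell_k|\to\infty$.

\subsubsection*{Weak containment and induction}
We denote by $\supp\pi$ the set of irreducible representations weakly contained in $\pi$. This family is weakly equivalent to $\pi$ \cite{Dix}.

Let $\sigma$ be a representation of a closed subgroup $E$ with Lie algebra $\e$, and let $\delta=\Delta_G/\Delta_E$ be the quotient of the modular functions. Then $|d\delta(Y)|=|\tr\ad_{\g/\e}Y|\le n\spr(Y)$. The representation $T=\Ind_E^G\sigma$ acts by left translation on functions satisfying $F(xe)=\delta(e)^{-1/2}\sigma(e)^{-1}F(x)$. For $\phi\in\Cc(G)$ put $\widetilde X\phi(x)=\frac{d}{ds}\phi(\exp(-sX)x)|_{s=0}$. Given a vector $y$ of $\sigma$, the function $F_\phi(x)=\int_E\phi(xe)\delta(e)^{1/2}\sigma(e)y\,de$ is a smooth vector of $T$. It satisfies $dT(X)F_\phi=F_{\widetilde X\phi}$ and
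\begin{equation}\label{norm}
\|F_\phi\|^2=\int_G\int_E\phi(x)\overline{\phi(xe)}\,\delta(e)^{1/2}\,\overline{\lara{\sigma(e)y,y}}\,de\,dx,
\end{equation}
with left Haar measures (see \cite{Bla} and \cite[Chapter 6]{Fol}).

\subsubsection*{The wave front set of a representation}
Let $\Omega\subseteq\g$ be a ball about $0$ on which $\exp$ is a chart. We put $m_{u,v}(X)=\lara{\pi(\exp X)u,v}$ and $\pi[\chi]=\int\chi(X)\pi(\exp X)\,dX$. The Fourier transform has kernel $e^{-i\eta(X)}$, so that $\widehat{\chi m_{u,v}}(\eta)=\lara{\pi[\chi e^{-i\eta}]u,v}$. By definition, $\WF(\pi)$ consists of $0$ and of the closure of the union of the fibres over $0$ of the sets $\WF(m_{u,v})$.

By \cite[Theorem 1.4]{Howe} (see also \cite[Section 2]{HHO}), a point $\xi\ne0$ lies outside $\WF(\pi)$ if and only if there are $\phi\in\Cc(\Omega)$ with $\phi(0)=1$ and a conic neighborhood $\Gamma$ of $\xi$ such that
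\begin{equation}\label{howe}
\sup_{\eta\in\Gamma}\lara{\eta}^l\,\|\pi[\phi e^{-i\eta}]\|<\infty\qquad\text{for every }l.
\end{equation}

\subsubsection*{Basic functionals}
A net $(U_\eps)_{\eps\in(0,1]}$ of continuous functions on $\Omega$ with $\sup|U_\eps|=O(\eps^{-N})$ for some $N$ defines a basic functional $U$ on the Colombeau algebra $\G_{\mathrm c}(\Omega)$. We use its two wave front sets only through the characterization proved in \cite[Subsection 3.2]{Gar}. It says that $(0,\xi)\notin\WF_\G(U)$ if and only if there are $\phi$ and $\Gamma$ as above and a negligible tempered net $(n_\eps)_\eps$ such that
\begin{equation}\label{garetto}
\forall l\ \exists N\qquad\sup_{\eta\in\Gamma}\lara{\eta}^l\,|\widehat{\phi U_\eps}(\eta)-n_\eps(\eta)|=O(\eps^{-N}).
\end{equation}
The set $\WF_{\Ginf}(U)$ is characterized in the same way, with $N$ independent of $l$. The zero net is negligible, and every negligible net satisfies $\sup_\eta\lara{\eta}^{-N_0}|n_\eps(\eta)|=O(\eps^p)$ for some $N_0$ and all $p$.

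\section{Generalized matrix coefficients: ellipticity and wave front sets}\label{sec_wf}

In this section $G$ is any Lie group. The arguments are variations on \cite{CF,Gar,Howe}, included to make the paper self-contained.

\begin{definition}
A \emph{generalized coefficient} of $\pi$ is the basic functional defined by a net $(m_{u_\eps,v_\eps})_\eps$, where $\|u_\eps\|+\|v_\eps\|=O(\eps^{-N})$ for some $N$. The set $\WF_\G(\pi)$ consists of $0$ and of all $\xi$ such that $(0,\xi)\in\WF_\G(U)$ for some generalized coefficient $U$. The set $\WF_{\Ginf}(\pi)$ is defined likewise.
\end{definition}

Since \eqref{howe} implies \eqref{garetto} with $n_\eps=0$ and with $N$ independent of $l$, we have
\begin{equation}\label{chain}
\WF_\G(\pi)\subseteq\WF_{\Ginf}(\pi)\subseteq\WF(\pi).
\end{equation}

\begin{definition}
For $\xi\in\g^*$ we set
\[
d_\pi(\xi)=\inf_v\Big(\sum_{j=1}^n\|(d\pi(X_j)-i\xi(X_j))v\|^2\Big)^{1/2},
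\]
where $v$ runs over the smooth unit vectors of $\pi$.
\end{definition}

The sum does not depend on the orthonormal basis. The definition and the next lemma apply to any Euclidean norm on the Lie algebra.

\begin{lemma}\label{lem_weak}
The infimum may be taken over the unit vectors of the form $\pi(\phi)u$ with $\phi\in\Cc(G)$. If $\pi$ is weakly equivalent to a family $\mathcal S$ of representations, then $d_\pi=\inf_{\varsigma\in\mathcal S}d_\varsigma$.
\end{lemma}

\begin{proof}
Let $v$ be smooth and let $(\phi_k)$ be an approximate identity. Then $\pi(\phi_k)v\to v$ and
\[
d\pi(X)\pi(\phi_k)v=\int\phi_k(x)\pi(x)d\pi(\Ad(x^{-1})X)v\,dx\to d\pi(X)v.
\]
This gives the first claim. Now put $\phi_j=(\widetilde X_j-i\xi(X_j))\phi$ and let $c\ge0$. By the first claim, $d_\pi(\xi)\ge c$ if and only if $\pi(\sum_j\phi_j^**\phi_j-c^2\phi^**\phi)\ge0$ for all $\phi$. A self-adjoint element of $C^*(G)$ is positive in $\pi$ if and only if it is positive in every member of $\mathcal S$.
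\end{proof}

\begin{proposition}\label{prop_wf}
Let $\xi\ne0$.
\begin{itemize}
\item[(i)] If $|\ell_k|\to\infty$, $\ell_k/|\ell_k|\to\xi/|\xi|$ and $d_\pi(\ell_k)=o(|\ell_k|)$, then $\xi\in\WF_\G(\pi)$.
\item[(ii)] If $d_\pi(\eta)\ge c|\eta|$, with $c>0$, for all large $\eta$ in a conic neighborhood of $\xi$, then $\xi\notin\WF(\pi)$.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ Put $t_k=|\ell_k|$. There are smooth unit vectors $v_k$ with $\|(d\pi(X)-i\ell_k(X))v_k\|\le o(t_k)|X|$. Hence $m_k=m_{v_k,v_k}$ satisfies
\begin{equation}\label{mk}
|m_k(X)-e^{i\ell_k(X)}|\le o(t_k)|X|.
\end{equation}
Fix a sequence $q(k)$ which takes every positive integer value infinitely often. Passing to a subsequence of $(\ell_k)$, we may assume that $\eps_k=t_k^{-1/q(k)}\le1$ decreases strictly to $0$. Let $U$ be the generalized coefficient with $U_{\eps_k}=m_k$ and $U_\eps=0$ for all other $\eps$.

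Suppose that \eqref{garetto} holds. Choose $b\in(0,1/2)$ such that $\Gamma$ contains the ball $|\eta-\ell_k|\le bt_k$ for large $k$. Choose a Schwartz function $\psi$ with $\int\psi=1$ and with $\widehat\psi$ supported in $|\eta|\le b$. By Fourier inversion and \eqref{mk},
\[
c_n\int\widehat\psi\Big(\frac{\ell_k-\eta}{t_k}\Big)\widehat{\phi m_k}(\eta)\,d\eta=\int t_k^n\psi(t_kX)e^{-i\ell_k(X)}\phi(X)m_k(X)\,dX\longrightarrow1.
\]
So $|\widehat{\phi m_k}|\ge c't_k^{-n}$, with $c'>0$, at some point of that ball. Taking $l=n+1$ in \eqref{garetto}, we find positive integers $N,N_0$ such that, for every $p$ and all large $k$,
\[
c't_k^{-n}\le C\eps_k^{-N}t_k^{-n-1}+C_p\eps_k^p\,t_k^{N_0}.
\]
For $p>(N+1)(N_0+n)$ the right-hand side is $o(t_k^{-n})$ along the indices with $q(k)=N+1$. This is a contradiction.

$(ii)$ Let $Z_j(X)=\frac{d}{ds}\log(\exp(sX_j)\exp X)|_{s=0}$, so that $Z_j(0)=X_j$. For $X_0$ near $0$ define $\eta'\in\g^*$ by $\eta'(X_j)=\eta(Z_j(X_0))$. We can choose $\phi$ with $\phi(0)=1$ and a conic neighborhood $\Gamma$ of $\xi$ such that $d_\pi(\eta')\ge c|\eta|/2$ for all $X_0\in\supp\phi$ and all large $\eta\in\Gamma$.

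Put $h=|\eta|^{-1/2}$. A partition of unity writes $\phi$ as a sum of $O(h^{-n})$ functions $\chi$ such that
\begin{equation}\label{amp}
\supp\chi\subseteq\{|X-X_0|\le h\}\ \text{ for some }X_0\in\supp\phi,\qquad|\partial^\alpha\chi|\le C_\alpha h^{-|\alpha|}.
\end{equation}
Integration by parts gives $(d\pi(X_j)-i\eta'(X_j))\pi[\chi e^{-i\eta}]=\pi[(P_j\chi)e^{-i\eta}]$, where
\[
P_j\chi=-\operatorname{div}(\chi Z_j)+i\eta\big(Z_j(X)-Z_j(X_0)\big)\chi.
\]
The range of $\pi[\chi e^{-i\eta}]$ consists of smooth vectors. The lower bound for $d_\pi(\eta')$ therefore yields
\[
\|\pi[\chi e^{-i\eta}]\|\le\frac{2h}{c}\sum_j\|\pi[(hP_j\chi)e^{-i\eta}]\|.
\]
The functions $hP_j\chi$ again satisfy \eqref{amp}, with the same $X_0$ and with new constants independent of $h$ and $X_0$. Iterating, we get $\|\pi[\chi e^{-i\eta}]\|=O(h^l)$ for every $l$. Summation over the partition gives \eqref{howe}.
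\end{proof}

\section{The orbit method for amenable groups: inducing data and orbital supports}\label{sec_orbits}

In Sections \ref{sec_orbits} and \ref{sec_est} the group $G$ is connected, simply connected and amenable, and $N=\exp\n$ is its nilradical. Thus $\g/\n$ is the direct sum of a compact semisimple algebra and an abelian one. The constructions of this section follow \cite{AK,Duf,Lip,Puk78}. We prove the properties on which the uniformity depends.

For a finite-dimensional Hermitian space $V$ let $\mathcal F(V)$ be the symmetric Fock space, with vacuum $y_0$. The creation operators $a^*(z)$ and their adjoints $a(z)$ satisfy $[a(z),a^*(w)]=\lara{w,z}$. The natural action of the unitary group of $V$ is denoted by $\Lambda$. For $z,w\in V$ and $\theta$ skew-Hermitian we put
\[
A(z,\theta)=a^*(z)-a(z)+d\Lambda(\theta),\qquad D(w)=\exp A(w,0).
\]

\subsection{The inducing subgroups}

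Fix $f\in\n^*$. Let $G_f$ be its stabilizer, with identity component $G_f^0$ and Lie algebra $\g_f$. Let $\n_f=\n\cap\g_f$ and $N_f=N\cap G_f=\exp\n_f$. For $\fk a\subseteq\n$ we put $\fk a^f=\{X\in\n:f([X,\fk a])=0\}$.

\begin{lemma}\label{lem_m}
There is a $G_f$-invariant subalgebra $\m\subseteq\n$ with the following properties, where $\fk d=\m^f$ and $\fk b=\fk d\cap\ker f$.
\begin{itemize}
\item[(i)] $[\m,\m]\subseteq\fk d\subseteq\m$ and $[\m,\fk d]\subseteq\fk b$.
\item[(ii)] $V_f=\m/\fk d$ has a $G_f$-invariant Hermitian structure such that $f([X,Y])=2\im\lara{z_X,z_Y}$, where $z_X$ is the class of $X\in\m$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\m$ minimal among the $G_f$-invariant subalgebras of $\n$ with $\m^f\subseteq\m$. Let $\fk b'$ be the largest ideal of $\m$ contained in $\ker f$.

Let $\fk a\supseteq\fk b'$ be an invariant ideal of $\m$ with $[\fk a,\fk a]\subseteq\fk b'$. Then $\m\cap\fk a^f$ is an invariant subalgebra, and it contains $(\m\cap\fk a^f)^f=\fk d+\fk a$. By minimality $f([\m,\fk a])=0$. So $\fk a\cap\ker f$ is an ideal, and it must equal $\fk b'$. We have shown that every invariant abelian ideal of $\m/\fk b'$ has dimension at most one and that $f$ is injective on it.

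If $\m/\fk b'$ had nilpotency class at least $3$, the last but one nonzero term of its lower central series would be an abelian ideal of dimension at least two. So the class is at most $2$. Since $f$ is injective on the centre, the centre is $\fk d/\fk b'$ and $\fk b'=\fk b$. This proves $(i)$.

The form $f([\cdot,\cdot])$ is symplectic on $V_f$. There is no nonzero invariant isotropic subspace, since it would lift to an abelian ideal of dimension at least two. Hence $V_f$ is a direct sum of irreducible $G_f$-modules which are symplectic subspaces. By the Jordan--H\"older theorem, each of them is a subquotient of an irreducible subquotient of the $G$-module $\g$.

On an irreducible real $G$-module the radical acts by real or complex scalars commuting with the compact Levi factor. So $G$ acts on it by similitudes of a Euclidean structure. A similitude which preserves a symplectic form is an isometry. The image of $G_f$ in $\mathrm{Sp}(V_f)$ is therefore relatively compact, and so it preserves a compatible Hermitian structure.
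\end{proof}

We fix such an $\m$ and such a Hermitian structure, and we put $M=\exp\m$, $E=G_fM$ and $\e=\g_f+\m$.

\begin{lemma}\label{lem_E}
\leavevmode
\begin{itemize}
\item[(i)] If $\spr(X)\le1$ and $\exp X\in E$, then $X\in\e$. In particular $E$ is closed, with Lie algebra $\e$ and identity component $E_0=G_f^0M$.
\item[(ii)] If $\xi\in\g^*$ agrees with $f$ on $\m$, there is $x\in\exp\fk d$ such that $(x\xi)|_\n=f$ and $(x\xi)|_\e=\xi|_\e$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The group $E$ preserves $\fk d$ and $\fk b$ and acts trivially on $\fk d/\fk b$. As $\spr(X)\le1$, the operator $\ad X$ is the principal logarithm of $\Ad(\exp X)$. Hence it preserves $\fk d$ and $\fk b$ and vanishes on $\fk d/\fk b$, so $f([X,\fk d])=0$.

The pairing $f([\cdot,\cdot])$ on $\g\times\n$ has left kernel $\g_f\subseteq\e$, and the annihilator of $\e$ in $\n$ is $\fk d$. So the annihilator of $\fk d$ in $\g$ is $\e$, and $X\in\e$. It follows that $E$ coincides with $\exp\e$ near the identity. It is thus locally closed, and hence closed.

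$(ii)$ We have $[\e,\fk d]\subseteq\fk b$, so $\exp\fk d$ fixes $\xi|_\e$. For the same reason the orbit $(\exp\fk d)f$ lies in the affine space of forms on $\n$ which agree with $f$ on $\m$. The orbit has dimension $\dim\fk d-\dim\n_f=\dim\n-\dim\m$, so it is open in this space. It is also closed, being an orbit of a unipotent group. Therefore it contains $\xi|_\n$.
\end{proof}

\subsection{Representations and their orbits}

Let $\pi_1$ be the representation of $M$ on $\mathcal F(V_f)$ with $d\pi_1(X)=if(X)+A(z_X,0)$. It is the Kirillov representation of $f|_\m$. If $u_x$ denotes the action of $x\in G_f$ on $V_f$, then $S(x,y)=\Lambda(u_x)\pi_1(y)$ is a representation of $G_f\ltimes M$. Let $\tau$ be a representation of $G_f$ in which $G_f\cap M=N_f$ acts by the character $\exp X\mapsto e^{if(X)}$. Then $\tau\otimes S$ descends to a representation $\sigma_{f,\tau}$ of $E$, and we put
\[
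T_{f,\tau}=\Ind_E^G\sigma_{f,\tau}.
\]

\begin{proposition}\label{prop_EH}
Every irreducible representation of $G$ is weakly equivalent to some $T_{f,\tau}$.
\end{proposition}

\begin{proof}
We use the generalized Effros--Hahn theorem of Gootman and Rosenberg \cite{GR}, in the setting of group extensions \cite{Green}. It states that, for $G$ amenable and $N$ closed and normal, every primitive ideal of $C^*(G)$ is the kernel of a representation induced from the stabilizer of some primitive ideal $P$ of $C^*(N)$, by a representation whose restriction to $N$ has kernel $P$.

By Kirillov's theory \cite{Kir}, $P$ is the kernel of the irreducible representation $\pi_f$ attached to some $f\in\n^*$. Its stabilizer is $G_fN$, and every representation of $N$ with kernel $P$ is a multiple of $\pi_f$.

A real polarization of $\m$ at $f$ is also a polarization of $\n$, so $\pi_f=\Ind_M^N\pi_1$. Thus $W=\Ind_{G_f\ltimes M}^{G_f\ltimes N}S$ extends $\pi_f$. By Schur's lemma, the inducing representation of $G_fN$ pulls back to a representation $\tau\otimes W$ of $G_f\ltimes N$, where $\tau$ is a representation of $G_f$. The kernel of $G_f\ltimes N\to G_fN$ consists of the pairs $(y^{-1},y)$ with $y\in N_f$. It acts in $S$, and hence in $W$, by the scalar $e^{if(\log y)}$. So $\tau$ has the required restriction to $N_f$. Finally $\tau\otimes W$ is induced from $\tau\otimes S$, and induction in stages concludes the proof.
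\end{proof}

The algebra $\g_f/\n_f$ embeds in $\g/\n$, so it is the sum of a compact semisimple algebra $\fk k$ and an abelian algebra. Its central extension $\g_f/(\n_f\cap\ker f)$ is therefore a direct sum $\fk k\oplus\fk h$, with $\fk h$ nilpotent of class at most $2$. Every $\tau_0\in\supp(\tau|_{G_f^0})$ is then a tensor product of two representations:
\begin{itemize}
\item[-] an irreducible representation $\rho_\lambda$ of highest weight $\lambda$ of the simply connected group $K$ with Lie algebra $\fk k$;
\item[-] the Kirillov representation of some $\nu\in\fk h^*$.
\end{itemize}
We extend $\lambda$ by zero on the root spaces. Then $\ell_{\tau_0}=\lambda+\nu$ is a form on $\g_f$ which agrees with $f$ on $\n_f$.

\begin{definition}\label{def_orb}
We set
\[
\Or_{f,\tau}=G\cdot\{\ell\in\g^*:\ \ell|_\n=f,\ \ \ell|_{\g_f}=\ell_{\tau_0}\text{ for some }\tau_0\in\supp(\tau|_{G_f^0})\}.
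\]
For each irreducible representation $\varsigma$ we choose $T_{f,\tau}$ weakly equivalent to $\varsigma$ and put $\Or_\varsigma=\Or_{f,\tau}$. The \emph{orbital support} of $\pi$ is $\Or(\pi)=\bigcup_{\varsigma\in\supp\pi}\Or_\varsigma$. For a connected amenable group which is not simply connected, we first lift $\pi$ to the universal cover.
\end{definition}

Our results hold for all the choices involved, and they depend only on the closure of $\Or(\pi)$.

\begin{remark}
\leavevmode
\begin{trivlist}
\item[(i)] This is the usual correspondence. For nilpotent $G$ the set $\Or_\varsigma$ is Kirillov's orbit, and for compact $G$ it is the orbit of the highest weight. For solvable $G$, the representations which Auslander and Kostant \cite{AK} and Puk\'anszky \cite{Puk73} attach to $\ell\in\g^*$ are of the form $T_{f,\tau}$ with $f=\ell|_\n$, and $\Or_{f,\tau}$ has the same closure as $G\ell$.
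\item[(ii)] Other normalizations, such as that of \cite{Duf}, shift $\ell|_\e$ by half sums of roots and of weights of $V_f$. Such a shift is a form $\beta$ on $\e$ with $|\beta(Y)|\le C\spr(Y)$. By \eqref{sp}, for every $x\in G$ it has an extension to $\g$ with $|x\beta|\le C$. Hence it moves $\Or(\pi)$ by a bounded Hausdorff distance, which does not affect the results below.
\end{trivlist}
\end{remark}

\subsection{Coherent representations}

Let $V$ be a Hermitian space and $K$ a simply connected compact group, both of dimension at most $n$. Let $v_\lambda$ be a unit highest weight vector of an irreducible representation $\rho_\lambda$ of $K$. We put
\[
\psi_{w,g}=D(w)y_0\otimes\rho_\lambda(g)v_\lambda\quad(w\in V,\ g\in K),\qquad\qquad\psi_0=y_0\otimes v_\lambda.
\]

\begin{definition}\label{def_coh}
A representation $\sigma$ of a connected Lie subgroup $E_0$ of $G$, with Lie algebra $\e$, is \emph{coherent} if it acts on the tensor product of $\mathcal F(V)$ with the space of $\rho_\lambda$ and the following conditions hold.
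\begin{itemize}
\item[(i)] $d\sigma(Y)=ic(Y)+A(z_Y,\theta_Y)\otimes1+1\otimes d\rho_\lambda(\kappa_Y)$, where $c(Y)\in\R$, $z_Y\in V$, $\theta_Y\in\fk u(V)$ and $\kappa_Y\in\fk k$ are linear in $Y\in\e$.
\item[(ii)] $\|\theta_Y\|\le\spr(Y)$ and $\|\ad\kappa_Y\|\le\spr(Y)$.
\item[(iii)] Every $\psi_{w,g}$ is a multiple of a vector in $\sigma(E_0)\psi_0$.
\end{itemize}
We then put $\ell_\sigma(Y)=c(Y)+\lambda(\kappa_Y)$ and $\Or_\sigma=E_0\ell_\sigma\subseteq\e^*$.
\end{definition}

Here $\fk k$ carries the norm given by its Killing form. Only finitely many algebras $\fk k$ occur, so a constant depending on $\fk k$ may be taken to depend only on $n$.

\begin{proposition}\label{prop_data}
The restriction of $\sigma_{f,\tau}$ to $E_0$ is weakly equivalent to a family $\mathcal S$ of coherent representations such that
\begin{equation}\label{orbit}
\Or_{f,\tau}=G\cdot\{\xi\in\g^*:\ \xi|_\e\in\Or_\sigma\text{ for some }\sigma\in\mathcal S\}.
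\end{equation}
\end{proposition}

\begin{proof}
Tensor products preserve weak equivalence. So we may take for $\mathcal S$ the representations $\sigma$ of $E_0$ defined by $\tau_0\otimes S$, where $\tau_0\in\supp(\tau|_{G_f^0})$.

Let $V'$ be the quotient of $\fk h$ by the radical of $\nu([\cdot,\cdot])$, with a compatible Hermitian structure. The Kirillov representation of $\nu$ acts on $\mathcal F(V')$ by the same formula as $\pi_1$. Thus condition $(i)$ holds with $V=V_f\oplus V'$. Here $\theta_Y$ is the action of $\ad Y$ on $V_f$, extended by zero, and $\kappa_Y$ is the component in $\fk k$ of the class of $Y$ in $\e/\m=\g_f/\n_f$.

The operators $\theta_Y|_{V_f}$ and $\ad\kappa_Y$ are skew and are induced by $\ad Y$ on subquotients of $\g$. This gives $(ii)$. For $(iii)$, note that $G_f^0$ fixes the vacuum of $\mathcal F(V_f)$ and moves $\psi_0$, up to phases, to every $\psi_{w,g}$ with $w\in V'$. The group $M$ then provides the displacements along $V_f$.

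The form $\ell_\sigma$ equals $f$ on $\m$ and $\ell_{\tau_0}$ on $\g_f$. This gives the inclusion $\subseteq$ in \eqref{orbit}. The opposite inclusion follows from Lemma \ref{lem_E}$(ii)$.
\end{proof}

\section{Uniform estimates for approximate eigenvalues}\label{sec_est}

We treat the coherent representations first and then pass to induced ones. In Subsection \ref{sub_coh} all constants depend only on $n$.

\subsection{Estimates for coherent representations}\label{sub_coh}

We identify $\fk k^*$ with $\fk k$ and write $\fk k=\fk t\oplus\bigoplus_{\alpha>0}\fk k_\alpha$, where the $\fk k_\alpha$ are the real root planes. We put $\lambda_\alpha=(\lambda,\alpha)\ge0$. The point of the next lemma is that the bound does not grow with $\lambda$.

\begin{lemma}\label{lem_K}
Let $\lambda$ be dominant and let $\zeta=\lambda+\sum_{\alpha>0}\zeta_\alpha$, where $\zeta_\alpha\in\fk k_\alpha$ and $|\zeta_\alpha|^2\le B\lambda_\alpha$. Then $\dist(\zeta,K\lambda)\le CB$.
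\end{lemma}

\begin{proof}
Let $\zeta^+$ be the dominant conjugate of $\zeta$. It suffices to show that $0\le(\varpi,\zeta^+-\lambda)\le CB$ for every fundamental weight $\varpi$.

Put $H(Z)=-i\,d\rho_\varpi(Z)$. The largest eigenvalue of $H(\zeta)$ is $(\varpi,\zeta^+)$. Testing $H(\zeta)$ on the highest weight vector gives the lower bound.

The operator $P=(\varpi,\lambda)-H(\lambda)$ acts on the weight space of $\mu$ by the scalar $(\varpi-\mu,\lambda)\ge0$. This scalar is at least $\lambda_\alpha$ when $\mu+\alpha$ is also a weight. Write $H(\zeta_\alpha)=R+R^*$, where $R$ raises weights by $\alpha$ and $\|R\|\le C|\zeta_\alpha|$. Then $\|Ry\|\le CB^{1/2}\|P^{1/2}y\|$ for all $y$. For a unit vector $y$ we conclude that
\[
\lara{H(\zeta)y,y}\le(\varpi,\lambda)-\|P^{1/2}y\|^2+CB^{1/2}\|P^{1/2}y\|\le(\varpi,\lambda)+C'B.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop_lower}
Let $\sigma$ be coherent, and give $\e$ any Euclidean norm with $\spr(Y)\le|Y|$. Then, with respect to this norm,
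\[
\dist(\xi,\Or_\sigma)\le d_\sigma(\xi)+C,\qquad\xi\in\e^*.
\]
\end{proposition}

\begin{proof}
The commutation relations give
\begin{equation}\label{displace}
D(w)^{-1}A(z_Y,\theta_Y)D(w)=A(z_Y+\theta_Yw,\theta_Y)+i\mu_w(Y),
\end{equation}
where $\mu_w(Y)=2\im\lara{z_Y,w}+\im\lara{\theta_Yw,w}$. By Definition \ref{def_coh}$(iii)$ it follows that, for all $w$ and $g$,
\begin{equation}\label{points}
-i\lara{d\sigma(\cdot)\psi_{w,g},\psi_{w,g}}=c+\mu_w+(g\lambda)\circ\kappa\in\Or_\sigma.
\end{equation}

Let $v$ be a smooth unit vector and let $(e_p)$ be an orthonormal basis of $V$. For each $\alpha$ with $\lambda_\alpha>0$, the space $d\rho_\lambda(\fk k_\alpha)v_\lambda$ lies in a complex line, in which we choose a unit vector $v_\alpha$. On $V\times K$ define
\begin{gather*}
F=\lara{v,\psi_{w,g}},\qquad F_p=\lara{v,D(w)a^*(e_p)y_0\otimes\rho_\lambda(g)v_\lambda},\\
F_\alpha=\lara{v,D(w)y_0\otimes\rho_\lambda(g)v_\alpha},\qquad J=\sum_p|F_p|^2+\sum_\alpha|F_\alpha|^2.
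\end{gather*}
By the orthogonality relations for the Heisenberg group and for $K$, there is a measure on $V\times K$ with $\int|\lara{v',D(w)y\otimes\rho_\lambda(g)y'}|^2=\|v'\|^2\|y\|^2\|y'\|^2$ for all $v',y,y'$. Hence $\int|F|^2=1$ and $\int J\le2n$.

Fix a point $(w,g)$ where $F\ne0$, and define $\xi_{w,g}\in\e^*$ by
\[
\xi_{w,g}(Y)=\im\frac{\lara{d\sigma(Y)v,\psi_{w,g}}}{F}=-\im\frac{\lara{v,d\sigma(Y)\psi_{w,g}}}{F}.
\]
Define also $u\in V$ and $\zeta\in\fk k^*$ by
\[
u=\frac12\sum_p\frac{F_p}{F}e_p,\qquad\zeta(Z)=-\im\frac{\lara{v,D(w)y_0\otimes\rho_\lambda(g)d\rho_\lambda(Z)v_\lambda}}{F}.
\]
Since $A(z,\theta)y_0=a^*(z)y_0$, formula \eqref{displace} yields
\begin{align*}
\xi_{w,g}(Y)&=c(Y)+\mu_w(Y)+2\im\lara{z_Y+\theta_Yw,u}+(g\zeta)(\kappa_Y)\\
&=c(Y)+\mu_{w+u}(Y)-\im\lara{\theta_Yu,u}+(g\zeta)(\kappa_Y).
\end{align*}
The form $\zeta$ equals $\lambda$ on $\fk t$. For $Z\in\fk k_\alpha$ we have $\|d\rho_\lambda(Z)v_\lambda\|^2\le C\lambda_\alpha|Z|^2$, so $|\zeta_\alpha|^2\le C\lambda_\alpha J/|F|^2$. Lemma \ref{lem_K} gives $\dist(g\zeta,K\lambda)\le CJ/|F|^2$. Moreover $|u|^2\le J/|F|^2$, and $\|\theta_Y\|+|\kappa_Y|\le C|Y|$ by Definition \ref{def_coh}$(ii)$. Comparing with \eqref{points}, we obtain
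\[
\dist(\xi_{w,g},\Or_\sigma)\le CJ/|F|^2.
\]

Let $(Y_j)$ be an orthonormal basis of $\e$ and put $v_j=(d\sigma(Y_j)-i\xi(Y_j))v$. Then $(\xi_{w,g}-\xi)(Y_j)=\im(\lara{v_j,\psi_{w,g}}/F)$, and therefore
\[
\dist(\xi,\Or_\sigma)\,|F|^2\le|F|\Big(\sum_j|\lara{v_j,\psi_{w,g}}|^2\Big)^{1/2}+CJ.
\]
This inequality is trivially true where $F=0$. Integrating it and using the Cauchy--Schwarz inequality, we get $\dist(\xi,\Or_\sigma)\le(\sum_j\|v_j\|^2)^{1/2}+2nC$.
\end{proof}

For the opposite estimate we need to know that the coefficient of $\psi_0$ is nearly Gaussian, with an error which is small relative to the exponent.

\begin{lemma}\label{lem_gauss}
There is $c_0>0$ with the following property. For every coherent $\sigma$ there is a quadratic form $Q\ge0$ on $\e$ such that, whenever $\spr(Y)\le c_0$,
\[
\lara{\sigma(\exp Y)\psi_0,\psi_0}=e^{i\ell_\sigma(Y)-\Psi(Y)}\qquad\text{with}\quad|\Psi(Y)-\tfrac12Q(Y)|\le C\spr(Y)\,Q(Y).
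\]
\end{lemma}

\begin{proof}
The coefficient is the product of $e^{ic(Y)}$, a Fock factor and a factor coming from $K$. The exponents add, so it is enough to treat each factor.

We have $e^{sA(z,\theta)}y_0=b(s)e^{a^*(w(s))}y_0$, where $w'=z+\theta w$, $b'=-\lara{w,z}b$, $w(0)=0$ and $b(0)=1$. Hence
\[
\lara{e^{A(z,\theta)}y_0,y_0}=\exp\Big(-\int_0^1(1-s)\lara{e^{s\theta}z,z}\,ds\Big).
\]
The integral differs from $|z|^2/2$ by at most $\|\theta\||z|^2$.

The coefficient of $v_\lambda$ is a product of powers of the coefficients of the vectors $v_\varpi$, with $\varpi$ fundamental. The operator $B=d\rho_\varpi(\kappa_Y)-i\varpi(\kappa_Y)$ is skew-Hermitian, with $\lara{Bv_\varpi,v_\varpi}=0$ and $\|B\|\le C\spr(Y)$. Taylor's formula gives
\[
\lara{e^Bv_\varpi,v_\varpi}=1-\tfrac12\|Bv_\varpi\|^2+O(\|B\|\,\|Bv_\varpi\|^2).
\]
For small $\|B\|$ its logarithm is $-\frac12\|Bv_\varpi\|^2(1+O(\|B\|))$, and $\|Bv_\varpi\|^2$ is a quadratic form in $Y$.
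\end{proof}

\subsection{Estimates for induced representations}

For a subalgebra $\e$ and $x\in G$, let $d^x_\sigma$ and $\dist_x$ refer to the norm $Y\mapsto|\Ad(x)Y|$ on $\e$. Put $\xi^x=(x^{-1}\xi)|_\e$. A form on a subspace extends without increase of norm, so for $S\subseteq\e^*$ we have
\begin{equation}\label{dist}
\dist_x(\xi^x,S)=\dist\big(\xi,\ x\cdot\{\ell\in\g^*:\ell|_\e\in S\}\big).
\end{equation}

\begin{lemma}\label{lem_ind}
Let $\sigma$ be a representation of any closed subgroup $E$, and let $T=\Ind_E^G\sigma$. Then $d_T(\xi)\ge\inf_{x\in G}d^x_\sigma(\xi^x)-n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_weak} it suffices to consider vectors $F=T(\phi)F_0$. These are smooth functions on $G$. Their covariance shows that each $F(x)$ is a smooth vector of $\sigma$ and that
\[
\big(dT(\Ad(x)Y)F\big)(x)=\big(d\sigma(Y)+\tfrac12d\delta(Y)\big)F(x),\qquad Y\in\e.
\]
By \eqref{sp}, $|d\delta(Y)|\le n|\Ad(x)Y|$. Using an orthonormal basis of $\g$ which extends one of $\Ad(x)\e$, we obtain
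\[
\Big(\sum_j\big\|\big((dT(X_j)-i\xi(X_j))F\big)(x)\big\|^2\Big)^{1/2}\ge(d^x_\sigma(\xi^x)-n)\,\|F(x)\|.
\]
We may assume that the claimed lower bound is positive. It then remains to square and to integrate over $G/E$.
\end{proof}

\begin{proposition}\label{prop_T}
There is a constant $C$, depending only on $G$ and on the norm of $\g$, such that every $T=T_{f,\tau}$ satisfies:
\begin{itemize}
\item[(i)] $\dist(\xi,\Or_{f,\tau})\le d_T(\xi)+C$ for all $\xi\in\g^*$;
\item[(ii)] $d_T(\ell)\le C\lara{\ell}^{1/2}$ for all $\ell\in\Or_{f,\tau}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the family given by Proposition \ref{prop_data}.

$(i)$ By \eqref{sp}, Proposition \ref{prop_lower} applies to each of the norms $|\Ad(x)\cdot|$. Together with \eqref{dist} and \eqref{orbit}, it gives
\[
d^x_\sigma(\xi^x)\ge\dist(\xi,\Or_{f,\tau})-C,\qquad\sigma\in\mathcal S,\ x\in G.
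\]
By Lemma \ref{lem_weak}, applied to $E_0$, the same bound holds for $\sigma_{f,\tau}$. Lemma \ref{lem_ind} now gives the claim.

$(ii)$ Conjugating $E$ and $\sigma_{f,\tau}$ does not change the class of $T$. It preserves Lemma \ref{lem_E}$(i)$ and coherence, because $\spr$ is invariant. By \eqref{orbit} we may thus assume that $\ell|_\e=\ell_\sigma$ for some $\sigma\in\mathcal S$.

Fix $\psi\in\Cc(\g)$ with $0\le\psi\le1$, equal to $1$ for $|X|\le1$ and to $0$ for $|X|\ge2$. Let $r=\gamma\lara{\ell}^{-1/2}$, where the small constant $\gamma>0$ will depend only on $G$ and on the norm. Define $\phi\in\Cc(G)$, supported near the identity, by
\[
\phi(\exp X)=e^{-i\ell(X)}\psi(X/r),
\]
and put $\phi_j=(\widetilde X_j-i\ell(X_j))\phi$. In exponential coordinates $\widetilde X_j=-Z_j$, with $Z_j(X)=X_j+O(|X|)$. Hence
\begin{equation}\label{phij}
|\phi_j|\le C(|\ell|r+r^{-1})\le C\gamma^{-1}\lara{\ell}^{1/2}.
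\end{equation}
Suppose that $x=\exp X$ and $xe=\exp X'$ lie in $\supp\phi$, with $e\in E$. Then $e=\exp Y$ with $|Y|\le5r$ and $X'=X+Y+O(r^2)$. By Lemma \ref{lem_E}$(i)$, $Y$ belongs to $\e$.

For a continuous function $\Phi$ on $E_0$, and for $\chi$ equal to $\phi$ or $\phi_j$, put
\[
\mathcal N_\Phi(\chi)=\int_G\int_{E_0}\chi(x)\overline{\chi(xe)}\,\delta(e)^{1/2}\,\overline{\Phi(e)}\,de\,dx.
\]
If $\Phi=\lara{\sigma_{f,\tau}(\cdot)y,y}$, then $\mathcal N_\Phi(\chi)=\|F_\chi\|^2$ by \eqref{norm}. Therefore
\begin{equation}\label{test}
d_T(\ell)^2\,\mathcal N_\Phi(\phi)\le\sum_j\mathcal N_\Phi(\phi_j).
\end{equation}
This inequality is preserved under sums and locally uniform limits of the functions $\Phi$. Since $\sigma$ is weakly contained in $\sigma_{f,\tau}|_{E_0}$, it holds for $\Phi=\lara{\sigma(\cdot)\psi_0,\psi_0}$, which we fix from now on.

Let $Q$ be as in Lemma \ref{lem_gauss}. For $|Y|\le5r$ and $\gamma$ small we have $\operatorname{Re}\Psi\ge Q/3$, and so
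\[
|e^{-\Psi}-e^{-Q/2}|\le CrQe^{-Q/3}\le C're^{-Q/4}.
\]
We normalize the Haar measures of $G$ and $E_0$ to have density $1$ at the origin in exponential coordinates. These densities and $\delta^{1/2}$ are $1+O(r)$ on the domain of integration, uniformly in $E$. Also $\ell(X'-X-Y)=O(\gamma^2)$. Consequently the integrand of $\mathcal N_\Phi(\phi)$, with respect to $dY\,dX$, is
\[
\psi(X/r)\,\psi(X'/r)\,\big(e^{-Q(Y)/2}+O(\gamma)e^{-Q(Y)/4}\big).
\]
The two cut-off factors equal $1$ when $|X|,|Y|\le r/4$. Define
\[
I=\int_{Y\in\e,\,|Y|\le r/4}e^{-Q(Y)/2}\,dY,\qquad I'=\int_{Y\in\e,\,|Y|\le5r}e^{-Q(Y)/4}\,dY.
\]
The substitution $Y=20Y'$ shows that $I'\le20^nI$, whatever the form $Q$ may be. We can therefore fix $\gamma$ so small that
\[
\mathcal N_\Phi(\phi)\ge c\,r^nI-C\gamma r^nI'\ge\tfrac c2\,r^nI,
\]
with $c>0$ depending only on $n$. On the other hand, \eqref{phij} and the bound $|\Phi(\exp Y)|\le e^{-Q(Y)/4}$ give $\mathcal N_\Phi(\phi_j)\le C\lara{\ell}\,r^nI$. Inserting both estimates in \eqref{test} completes the proof.
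\end{proof}

\section{Wave front sets and orbital supports}\label{sec_main}

We can now treat an arbitrary representation. Neither $d_\pi$ nor the wave front sets change when $\pi$ is lifted to the universal cover, so $G$ need not be simply connected.

\begin{theorem}\label{thm_estimates}
Let $G$ be a connected amenable Lie group. There is a constant $C$ such that, for every unitary representation $\pi$ of $G$,
\begin{itemize}
\item[(i)] $\dist(\xi,\Or(\pi))\le d_\pi(\xi)+C$ for all $\xi\in\g^*$;
\item[(ii)] $d_\pi(\ell)\le C\lara{\ell}^{1/2}$ for all $\ell\in\Or(\pi)$.
\end{itemize}
\end{theorem}

\begin{proof}
The representations $T_{f,\tau}$ chosen in Definition \ref{def_orb} for the members of $\supp\pi$ form a family weakly equivalent to $\pi$. By Lemma \ref{lem_weak}, $d_\pi$ is the infimum of their functions $d_{T_{f,\tau}}$. Both assertions now follow from Proposition \ref{prop_T}.
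\end{proof}

\begin{theorem}\label{thm_main}
For every unitary representation $\pi$ of a connected amenable Lie group,
\[
\WF(\pi)=\WF_{\Ginf}(\pi)=\WF_\G(\pi)=\AC(\Or(\pi)).
\]
\end{theorem}

\begin{proof}
Theorem \ref{thm_estimates}$(ii)$ and Proposition \ref{prop_wf}$(i)$ give $\AC(\Or(\pi))\subseteq\WF_\G(\pi)$.

If $\xi\notin\AC(\Or(\pi))$, there is $c>0$ such that $\dist(\eta,\Or(\pi))\ge2c|\eta|$ for all large $\eta$ in a conic neighborhood of $\xi$. By Theorem \ref{thm_estimates}$(i)$ and Proposition \ref{prop_wf}$(ii)$, we get $\xi\notin\WF(\pi)$. Thus $\WF(\pi)\subseteq\AC(\Or(\pi))$, and \eqref{chain} closes the chain of inclusions.
\end{proof}

The following consequence is the amenable counterpart of \cite[Theorem 1.2]{HW}. The subgroup is arbitrary, and no invariant density on the quotient is required. We write $\fk h^\perp$ for the annihilator of $\fk h$ in $\g^*$.

\begin{corollary}
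Let $H$ be a closed subgroup, with Lie algebra $\fk h$, of a connected amenable Lie group $G$. Then
\[
\AC\big(\Or(L^2(G/H))\big)=\overline{G\cdot\fk h^\perp}.
\]
Moreover $\dist(\ell,G\cdot\fk h^\perp)\le C\lara{\ell}^{1/2}$ for all $\ell\in\Or(L^2(G/H))$, with $C$ independent of $H$.
\end{corollary}

\begin{proof}
We may pass to the universal cover. Put $T=L^2(G/H)=\Ind_H^G1$. Lemma \ref{lem_ind} and \eqref{dist} give $\dist(\xi,G\cdot\fk h^\perp)\le d_T(\xi)+n$. With Theorem \ref{thm_estimates}$(ii)$ this proves the second assertion. Since $G\cdot\fk h^\perp$ is a cone, it also proves the inclusion $\subseteq$.

By \cite[Theorem 1.1]{HHO}, $\WF(\Ind_H^G1)\supseteq\overline{G\cdot\fk h^\perp}$ for every closed subgroup of a Lie group. Theorem \ref{thm_main} then gives the opposite inclusion.
\end{proof}

\begin{remark}
\leavevmode
\begin{trivlist}
\item[(i)] The exponent $1/2$ in Theorem \ref{thm_estimates} is optimal. For a smooth unit vector $v$ put $v_j=(d\pi(X_j)-i\xi(X_j))v$. Then $|\lara{d\pi([X_j,X_k])v,v}|\le2\|v_j\|\|v_k\|$, and hence $|\xi([X_j,X_k])|\le d_\pi(\xi)^2+d_\pi(\xi)$.
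\item[(ii)] Amenability enters through the compactness of $\fk k$ and of the action on $V_f$, and through Proposition \ref{prop_EH}. We do not settle \eqref{formula} for tempered representations of groups which are neither amenable nor reductive.
\end{trivlist}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} L.~Auslander and B.~Kostant. Polarization and unitary representations of solvable Lie groups. \emph{Invent. Math.} 14 (1971), 255--354.

\bibitem{Bla} R.~J. Blattner. Positive definite measures. \emph{Proc. Amer. Math. Soc.} 14 (1963), 423--428.

\bibitem{BW} J.~Budde and T.~Weich. Wave front sets of nilpotent Lie group representations. arXiv:2103.02968.

\bibitem{CLV} A.~Cerjan, T.~A. Loring and F.~Vides. Quadratic pseudospectrum for identifying localized states. \emph{J. Math. Phys.} 64 (2023), 023501.

\bibitem{CF} A.~C\'ordoba and C.~Fefferman. Wave packets and Fourier integral operators. \emph{Comm. Partial Differential Equations} 3 (1978), 979--1005.

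\bibitem{Dix} J.~Dixmier. \emph{$C^*$-algebras}. North-Holland, 1977.

\bibitem{Duf} M.~Duflo. Construction de repr\'esentations unitaires d'un groupe de Lie. In \emph{Harmonic Analysis and Group Representations}, Liguori, Naples, 1982, 129--221.

\bibitem{Fol} G.~B. Folland. \emph{A Course in Abstract Harmonic Analysis}. CRC Press, 1995.

\bibitem{Gar} C.~Garetto. Microlocal analysis in the dual of a Colombeau algebra: generalized wave front sets and noncharacteristic regularity. \emph{New York J. Math.} 12 (2006), 275--318. arXiv:math/0511297.

\bibitem{GR} E.~C. Gootman and J.~Rosenberg. The structure of crossed product $C^*$-algebras: a proof of the generalized Effros--Hahn conjecture. \emph{Invent. Math.} 52 (1979), 283--298.

\bibitem{Green} P.~Green. The local structure of twisted covariance algebras. \emph{Acta Math.} 140 (1978), 191--250.

\bibitem{HHO} B.~Harris, H.~He and G.~\'Olafsson. Wave front sets of reductive Lie group representations. \emph{Duke Math. J.} 165 (2016), 793--846. arXiv:1308.1863.

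\bibitem{HW} B.~Harris and T.~Weich. Wave front sets of reductive Lie group representations III. arXiv:1503.08431.

\bibitem{Howe} R.~Howe. Wave front sets of representations of Lie groups. In \emph{Automorphic Forms, Representation Theory and Arithmetic (Bombay, 1979)}, Tata Institute, 1981, 117--140.

\bibitem{KV} M.~Kashiwara and M.~Vergne. $K$-types and singular spectrum. In \emph{Non-Commutative Harmonic Analysis}, Lecture Notes in Math. 728, Springer, 1979, 177--200.

\bibitem{Kir} A.~A. Kirillov. Unitary representations of nilpotent Lie groups. \emph{Russian Math. Surveys} 17 (1962), no.~4, 53--104.

\bibitem{Lip} R.~L. Lipsman. Orbit theory and representations of Lie groups with co-compact radical. \emph{J. Math. Pures Appl.} 61 (1982), 17--39.

\bibitem{LWWX} J.~Liu, H.~Wang, H.~Wang and H.~Xu. Approximate synthetic spectra of quantum systems associated with compact Lie groups. arXiv:2611.04306.

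\bibitem{Man} D.~Manchon. Front d'onde et propagation des singularit\'es pour un vecteur-distribution. \emph{Colloq. Math.} 81 (1999), 161--191.

\bibitem{NV} P.~D. Nelson and A.~Venkatesh. The orbit method and analysis of automorphic forms. \emph{Acta Math.} 226 (2021), 1--209.

\bibitem{Per} A.~Perelomov. \emph{Generalized Coherent States and Their Applications}. Springer, 1986.

\bibitem{Puk73} L.~Puk\'anszky. The primitive ideal space of solvable Lie groups. \emph{Invent. Math.} 22 (1973), 75--118.

\bibitem{Puk78} L.~Puk\'anszky. Unitary representations of Lie groups with cocompact radical and applications. \emph{Trans. Amer. Math. Soc.} 236 (1978), 1--49.

\bibitem{Ros} W.~Rossmann. Picard--Lefschetz theory and characters of a semisimple Lie group. \emph{Invent. Math.} 121 (1995), 579--611.

\end{thebibliography}

\end{document}
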